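\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[A flow with surgery for $k$-convex hypersurfaces]{A flow with surgery for $k$-convex hypersurfaces in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a flow with surgery for closed, embedded, $k$-convex hypersurfaces in a Riemannian manifold of dimension $n+1$, for every $k \leq n-1$, under a lower bound for the $k$-th intermediate Ricci curvature. The velocity is the mean curvature plus a large constant. As the surgery scale tends to zero, we obtain a flow through singularities which satisfies a sharp inscribed radius estimate.
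\end{abstract}
\maketitle

\section{Introduction}

A hypersurface with principal curvatures $\lambda_1 \leq \dots \leq \lambda_n$ is called $k$-convex if $\lambda_1+\dots+\lambda_k>0$. Mean curvature flow preserves this condition in Euclidean space, and Huisken and Sinestrari \cite{HS2} constructed a flow with surgery in the case $k=2$. In a general Riemannian manifold, mean curvature flow does not preserve $k$-convexity for $k<n$. For this reason, Huisken's theorem on convex hypersurfaces \cite{Huisken} has a hypothesis involving the derivative of the ambient curvature. Andrews \cite{Andrews} removed that hypothesis by using a fully nonlinear flow. Brendle and Huisken \cite{BH} found a fully nonlinear flow which preserves two-convexity and admits surgeries, and Brendle and Hung \cite{BHung} proved a sharp inscribed radius estimate for it, extending \cite{Brendle}. For $k \geq 3$, Lynch \cite{Lynch} introduced fully nonlinear flows which preserve $k$-convexity, and proved a convexity estimate up to the first singular time. As far as we know, these flows have not been continued through singularities in the literature. For mean convex flows in Euclidean space, Sz\'ekelyhidi \cite{Sz} and Bamler, Schulze, and Wang \cite{BSW} have recently given two ways of resolving all singularities into finitely many surgeries.

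In this paper, we construct a flow through singularities, and a flow with surgery, for all $k \leq n-1$ in the Riemannian setting. It turns out that a quasilinear flow suffices. Throughout, we fix integers $1 \leq k \leq n-1$ and a number $\kappa \geq 0$. Let $\Omega$ be a compact, connected domain with nonempty smooth boundary in a Riemannian manifold $X^{n+1}$. We assume that
\begin{equation}\label{hyp}
\sum_{i=1}^k \bar{R}(e_i,e_0,e_i,e_0) \geq -k\kappa^2 \ \text{ in } \Omega, \qquad \lambda_1+\dots+\lambda_k > k\kappa \ \text{ on } \partial\Omega,
\end{equation}
where $e_0,\dots,e_k$ are arbitrary orthonormal vectors. For $k=2$, this is the hypothesis in \cite{BH}. Given a domain and a smooth point of its boundary, let $\mu$ denote the reciprocal of the inscribed radius at that point. (Only balls of radius at most a fixed fraction of the injectivity radius are considered.)

\begin{theorem}\label{weak}
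Assume \eqref{hyp}. Then there exist constants $c,C>0$ and a function $u \in C^{1,1}(\Omega)$, zero on $\partial\Omega$ and positive in the interior, with the following properties. The function $u$ is smooth outside the set $Z=\{Du=0\}$, which has Hausdorff dimension at most $k-1$. Outside $Z$, the level sets $M_t=\{u=t\}$ move inward with velocity $H+c$, and they satisfy
\[\lambda_1+\dots+\lambda_k \geq k\kappa+C^{-1}H, \qquad |\nabla^l h| \leq C_l \, H^{l+1}.\]
Moreover, for every $\delta>0$ there is a constant $C_\delta$ such that
\[\lambda_1 \geq -\delta H-C_\delta, \qquad \mu \leq \Big( \frac{1}{n-k+1}+\delta \Big) H+C_\delta\]
on $M_t \setminus Z$ for all $t$.
\end{theorem}

The coefficient $\frac{1}{n-k+1}$ is the value of $\mu/H$ on the cylinder $S^{n-k+1} \times \R^{k-1}$.

\begin{theorem}\label{surgery}
Assume \eqref{hyp}, and let $c$ and $u$ be as above. There is a constant $C$ with the following property. For every sufficiently large $\Lambda$, there exist times $0=t_0<\dots<t_{J+1}$ with $t_{j+1}-t_j \geq C^{-1}\Lambda^{-2}$, and smooth families of compact domains $E^j_t$, $t \in [t_j,t_{j+1}]$, such that $E^0_0=\Omega$, $E^J_t=\emptyset$, and:
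\begin{itemize}
\item[(i)] The hypersurfaces $\partial E^j_t$ move inward with velocity $H+c$, and
\[\lambda_1+\dots+\lambda_k \geq k\kappa+C^{-1}H, \qquad \mu \leq CH, \qquad 0<H \leq C\Lambda.\]
\item[(ii)] At time $t_{j+1}$, the domain $E^{j+1}$ is obtained from $E^j$ by an isotopy and the removal of finitely many handles of index at most $k-1$. These modifications take place in a set in which both boundaries satisfy $H \geq \Lambda$.
\item[(iii)] $\{u \geq t+C\Lambda^{-2}\} \subset E^j_t \subset \{u \geq t-C\Lambda^{-2}\}$.
\end{itemize}
\end{theorem}

Theorem \ref{surgery} shows that $\Omega$ is built from handles of index at most $k-1$. For $\kappa=0$, this topological conclusion goes back to Sha \cite{Sha} and Wu \cite{Wu}. Our surgeries are less rigid than those in \cite{HS2}, \cite{BH}: they do not insert standard caps, and the isotopy in (ii) need not move inward. We make no claim about the fully nonlinear flows in \cite{Lynch}. The case $k=n$ is omitted, since mean curvature flow itself preserves mean convexity; see \cite{HH} for its singularities.

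Let us outline the proofs. The constant $c$ contributes the Riccati term $c\,(h^2+\bar{R}(\cdot,\nu,\cdot,\nu))$ to the evolution of $h$. For large $c$, this term dominates the ambient error terms where the curvature is bounded, while the term $|h|^2h$ dominates them where the curvature is large. We carry out this argument on the elliptic regularization of the flow (cf. \cite{ES}, \cite{White2}). The price for adding $c$ is an unfavorable term $c\mu^2$ in the evolution of $\mu$, so that the two-point maximum principle of \cite{ALM} no longer gives noncollapsing. Instead, we prove an integral convexity estimate by the method of \cite{HS1} and \cite[Section 3]{BH}, and then use a point selection in the spirit of \cite{Perelman}. The blow-up limits are convex, hence noncollapsed by a theorem of Bourni, Langford, and Lynch \cite{BLL}. To construct the surgeries, we mollify $u$ as in \cite{BSW}, and make it uniformly Morse by the coloring argument of Donaldson \cite{Donaldson}. At each surgery time, the region of high curvature is replaced by a level set of this function. This keeps the constants from deteriorating.

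If $B$ is a symmetric bilinear form, $S_j(B)$ denotes the sum of its $j$ smallest eigenvalues. Equivalently, $S_j(B)$ is the minimum of $\tr_P B$ over all $j$-planes $P$. We write $D$ for the ambient connection and $\nabla$ for the connection of a hypersurface.

\section{Overview of results on ancient solutions}

Fix $\theta>0$. A \emph{model} is a smooth family of convex domains $K_t \subset \R^{n+2}$, $t \in (-\infty,0]$, whose boundaries move by mean curvature flow and satisfy $S_{k+1}(h) \geq \theta H>0$. Its arrival time is the function $U$ which equals $t$ on $\partial K_t$. The next theorem applies because $k+1 \leq n$.

\begin{theorem}\label{bll}\cite[Theorems 1.1 and 1.2, Proposition 3.2]{BLL}
Every model satisfies $\mu \leq H$ and $\bigcup_t K_t=\R^{n+2}$, and its arrival time satisfies $D^2U \leq 0$.
\end{theorem}

In particular, the theory of noncollapsed flows is available.

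\begin{theorem}\label{hk}\cite[Theorems 1.12, 1.14, and 1.19]{HK1}
The space of models with $0 \in \partial K_0$ and $H(0,0)=1$ is compact in $C^\infty_{\rm loc}$. Every model has a blow-down which is a shrinking $S^j \times \R^{n+1-j}$ with $j \geq n-k+1$. If $S_k(h)=0$ at a point, then up to that time the model is a shrinking $S^{n-k+1} \times \R^k$.
\end{theorem}

\begin{proposition}\label{models}
There are constants $A,\theta_1>0$ such that every model satisfies
\[|D^2U| \leq A-1, \qquad S_{k+1}(-D^2U) \geq 2\theta_1, \qquad \mu \leq \frac{H}{n-k+1}.\]
\end{proposition}

\begin{proof}
Since $D^2U$ is scale invariant, the first inequality follows from compactness. For the second one, it suffices to show that the kernel of $D^2U$ has dimension at most $k$. The restriction of $-D^2U$ to the tangent space is $h/H$. If the kernel were larger, we would therefore have $S_k(h)=0$, and the model would be $S^{n-k+1} \times \R^k$. But there the kernel has dimension $k$.

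For the last inequality we follow \cite{HK2}; see also \cite{Langford}. By compactness, the supremum of $\mu/H$ over all models is attained. The function $\mu$ is a viscosity subsolution of $\partial_t\mu=\Delta\mu+|h|^2\mu$ by \cite{ALM}. By the strong maximum principle, $\mu/H$ is constant at all earlier times on the extremal model. Passing to the blow-down, we see that this constant is $1/j$ with $j \geq n-k+1$.
\end{proof}

\section{Elliptic regularization}

We begin by choosing $c$. Fix $\kappa<\kappa_1<\kappa_2$ such that $S_k(h)>k\kappa_2$ on $\partial\Omega$. Consider a family of hypersurfaces in $\Omega \times \R$ with outward normal $\nu$ and inward velocity $V=H+c$. Put $R_\nu=\bar{R}(\cdot,\nu,\cdot,\nu)$ and $q=|h|^2+\Ric(\nu,\nu)$. The formula $\nabla_t h=\nabla^2V+V(h^2+R_\nu)$ and Simons' identity give
\begin{equation}\label{evol}
LV=qV, \qquad Lh=qh+c\,(h^2+R_\nu)+\mathcal{E},
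\end{equation}
where $L=\nabla_t-\Delta$ and $\mathcal{E}=\bar{R}*h+D\bar{R}$. Hence there is a constant $C_1>0$, \emph{independent of $c$}, such that
\begin{equation}\label{C1}
\tr_P\mathcal{E}+sq \geq \tfrac{1}{2}k\kappa_2\,|h|^2-C_1
\end{equation}
for all tangent $(k+1)$-planes $P$ and all $s \in [k\kappa_2,k\kappa_2+2]$. We define
\begin{equation}\label{c}
c=\frac{C_1+2}{k(\kappa_1^2-\kappa^2)}.
\end{equation}

For $0<\eps<1/c$, we consider the Dirichlet problem
\begin{equation}\label{reg}
-\Div\Big(\frac{Du_\eps}{W}\Big)+c=\frac{1}{W}, \quad W=\sqrt{\eps^2+|Du_\eps|^2}, \qquad u_\eps|_{\partial\Omega}=0.
\end{equation}
Let $z$ be the coordinate on $\R$, and let $e=\partial_z$. Put $U(x,z)=u_\eps(x)-\eps z$. Equation \eqref{reg} says that the hypersurfaces $N_t=\{U=t\}$, which are vertical translates of $N=N_0$, move with velocity $V=1/W=H+c$. We have
\begin{equation}\label{trans}
\langle e,\nu \rangle=\eps V, \qquad h(e^T,\cdot)=\eps\,\nabla V,
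\end{equation}
and \eqref{evol} holds on $N$ with $L=\eps^{-1}\nabla_{e^T}-\Delta$. From now on, constants are independent of $\eps$.

\begin{lemma}\label{exist}
Problem \eqref{reg} has a smooth solution. It satisfies $0 \leq u_\eps \leq C$ and $W \leq C$.
\end{lemma}

\begin{proof}
By the Leray--Schauder theorem \cite[Chapter 13]{GT}, existence follows from a $C^1$-bound for solutions of $-\Div(Du/W)=\sigma(1/W-c)$ with zero boundary values, uniform in $\sigma \in (0,1]$. Such a solution has no interior minimum, so $u \geq 0$. Let $d$ be the distance from $\partial\Omega$. By \eqref{hyp}, we have $\Ric \geq -n\kappa^2$, and $H>n\kappa$ on $\partial\Omega$. Thus $\Delta d<0$ in the barrier sense. At an interior maximum of $u-d/c$, we would have $W>1/c$ and $-\Div(Du/W)>0$, which is impossible. Hence $u \leq d/c$, and $|Du| \leq 1/c$ on $\partial\Omega$.

On the graph of $u/\eps$, let $w=\langle e,\nu \rangle=\eps/W$ and $b=\sigma/\eps$. Then $\Delta w=b\,\nabla_{e^T}w-qw$ and $\Delta z=-Hw$. Let $K>0$. At an interior minimum of $\log w+Kz$, we obtain
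\begin{align*}
0 &\leq -(bK+K^2)(1-w^2)-q-KHw \\
&\leq -(bK+K^2)(1-w^2)+\tfrac{n+1}{4}K^2w^2+n\kappa^2.
\end{align*}
If $bK+K^2>2n\kappa^2$, this forces $w^2 \geq \frac{1}{n+3}$. Taking $K^2=2n\kappa^2+1$ gives a gradient bound which is uniform in $\sigma$. For $\sigma=1$ we may take $K=(2n\kappa^2+1)\eps$. Then $0 \leq Kz \leq C$, and we conclude that $W \leq C$.
\end{proof}

Choose $T>0$ so small that the smooth flow $M_t$ of $\partial\Omega$ with velocity $H+c$ exists, foliates a collar, and satisfies $S_k(h)>k\kappa_2$ for $t \in [0,3T]$. Let $v$ denote its arrival time, which is defined on that collar.

\begin{lemma}\label{collar}
As $\eps \to 0$, we have $u_\eps \to v$ on $\{v<3T\}$, and $\liminf u_\eps \geq 3T$ on the rest of $\Omega$. Moreover, $N_t \to M_t \times \R$ locally smoothly for $t \in (0,3T)$.
\end{lemma}

\begin{proof}
Write \eqref{reg} as $Q(u_\eps)=1$, where $Q(f)=-\Delta f+W^{-2}D^2f(Df,Df)+cW$ and $W^2=\eps^2+|Df|^2$. If $\psi:\R \to \R$ is smooth and nondecreasing, then $|\psi''| \leq C\sqrt{\psi'}$ on $[0,3T]$, and so
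\begin{align*}
Q(\psi(v))&=\psi'-\frac{\eps^2}{W^2}\big(\psi''|Dv|^2+\psi'D^2v(\nu,\nu)\big)+c\,(W-\psi'|Dv|) \\
&=\psi'+O(\sqrt{\eps}).
\end{align*}
Suppose that $\psi(0)=0$. If $\psi'<1$ and $\psi$ is constant near $3T$, then $\psi(v)$ extends to a lower barrier on $\Omega$ for small $\eps$. If $\psi'>1$ and $\psi(3T)$ is large, then $\psi(v)$ is an upper barrier on the collar. This proves the first statement, with locally uniform convergence.

The normals of the hypersurfaces $N_t$ form a unit vector field $\nu$ with $\Div\nu=H \geq -c$. Let $\chi \geq 0$ be a test function. We apply the divergence theorem to $\chi\nu$ in the region between $N_t$ and $M_{t-s} \times \R$, and let $\eps \to 0$ and then $s \to 0$. This gives $\limsup \int_{N_t}\chi \leq \int_{M_t \times \R}\chi$. Hence the Gaussian density ratios at small scales are at most $1+o(1)$. The smooth convergence now follows from White's local regularity theorem, in its version for flows with additional forces \cite[Section 4]{White1}.
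\end{proof}

Let $\Omega'=\Omega \setminus \{v<T\}$, and let $N'$ be the part of $N$ which lies over $\Omega'$.

\section{Preservation of $k$-convexity}

Using Lemma \ref{exist}, we fix $\theta>0$ such that $\theta \leq V$ on $N$, and such that $S_k(h)>k\kappa_2+\theta(V+V^{-1})$ on the smooth hypersurface $M_T$.

\begin{proposition}\label{pinch}
If $\eps$ is sufficiently small, then $S_{k+1}(h) \geq k\kappa_2+\theta V$ on $N'$.
\end{proposition}

\begin{proof}
We show that the function
\[\Phi=S_{k+1}(h)-k\kappa_2-\theta\,(V+V^{-1})\]
is nonnegative. By Lemma \ref{collar}, $\Phi>0$ on $\partial N'$ for small $\eps$. Suppose that the claim fails along a sequence $\eps \to 0$. Let $K$ be a large constant, and consider an interior point where $e^{-Ku_\eps}\Phi/V$ attains its negative minimum. At this point, let $P$ be a $(k+1)$-plane which minimizes $\tr_Ph$. Extending $P$ by radial parallel transport gives a smooth upper barrier for $\Phi$, which we again denote by $\Phi$. Put $\Sigma=\tr_P(h^2+R_\nu)$. By \eqref{evol} and \eqref{C1},
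\begin{align*}
L\Phi-q\Phi &= c\,\Sigma+\tr_P\mathcal{E}+(k\kappa_2+2\theta V^{-1})\,q+2\theta V^{-3}|\nabla V|^2 \\
&\geq c\,\Sigma+\tfrac{1}{2}k\kappa_2|h|^2-C_1+2\theta V^{-3}|\nabla V|^2.
\end{align*}
On $N$ we have $u_\eps=\eps z$. Hence $|\nabla u_\eps| \leq \eps$ and $Lu_\eps=1-c\eps^2V \geq 1-c\eps$. At the minimum point, we therefore have
\begin{align*}
L\Phi-q\Phi &\leq \Phi\,\big(KLu_\eps-K^2|\nabla u_\eps|^2-2KV^{-1}\langle \nabla u_\eps,\nabla V \rangle\big) \\
&\leq -\tfrac{1}{2}K|\Phi|+\theta V^{-3}|\nabla V|^2+\theta^{-1}K^2\eps^2V\Phi^2
\end{align*}
for small $\eps$. Since $\eps V \leq 1$ and $|\Phi| \leq C(1+|h|)$, the last term can be absorbed, and we obtain
\begin{equation}\label{min}
\tfrac{1}{4}k\kappa_2|h|^2+\theta V^{-3}|\nabla V|^2+\tfrac{1}{2}K|\Phi|+c\,\Sigma \leq C_1+1.
\end{equation}
Note that $\Sigma$ is bounded from below. We may therefore fix $K$ so that \eqref{min} implies $|\Phi| \leq k(\kappa_2-\kappa_1)$, hence $\tr_Ph \geq k\kappa_1$. Moreover, \eqref{min} shows that $|h|$, $V$, and $|\nabla V|$ are bounded at the minimum points.

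We now pass to a subsequence along which the points in $\Omega'$, and $\nu$, $h$, and $P$, converge. By \eqref{trans}, the vector $e$ is tangential in the limit and lies in the kernel of $h$. The plane $P$ minimizes the trace and $\tr_Ph>0$, so $P$ contains the kernel of $h$. Thus $P=\R e \oplus P'$, where $P'$ is a $k$-plane tangent to $X$ with $\tr_{P'}h \geq k\kappa_1$. By \eqref{hyp}, $\Sigma \geq k\kappa_1^2-k\kappa^2$ in the limit. In view of \eqref{c}, this contradicts \eqref{min}.
\end{proof}

Since $k+1 \leq n$, Proposition \ref{pinch} implies
\begin{equation}\label{comp}
H \geq k\kappa_2, \qquad |h|+V \leq CH \qquad \text{on } N'.
\end{equation}

\section{$L^p$ estimates for the smallest curvature eigenvalue}

\begin{proposition}\label{Lp}
For every $\eta>0$ there is a constant $C(\eta)$ such that, for small $\eps$,
\[\eps\int_{N' \cap \{\lambda_1 \leq -\eta H\}}H^{n+4} \leq C(\eta).\]
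\end{proposition}

\begin{proof}
In this proof, the positive constants $C$ and $\gamma$ may depend on $\eta$, but not on $p$. The function
\[\varphi(h)=\eta H\log\tr\exp\Big(-\frac{h}{\eta H}\Big)+\eta\,|h|\]
is smooth and homogeneous of degree one on $\{H>0\}$, and both summands are convex. By \eqref{comp}, $-\lambda_1 \leq \varphi \leq -\lambda_1+B\eta H$, where $B$ is independent of $\eta$. Let
\[f=\max\{\varphi/H-(B+1)\eta,\,0\}.\]
Then $f$ is bounded, $\lambda_1 \leq -\eta H$ on $\{f>0\}$, and $f \geq \eta$ wherever $\lambda_1 \leq -(B+2)\eta H$. As $\eta$ is arbitrary, it suffices to bound $\eps\int f^pH^{n+4}$ for some $p$.

A nonzero, totally symmetric three-tensor cannot have the form $\xi \otimes h$ if $h$ has rank at least two. The Codazzi equations and compactness therefore give
\[|\nabla h|^2-|\nabla|h||^2 \geq \gamma\,|\nabla h|^2-C\]
on $\{f>0\}$. Using \eqref{evol} and \eqref{comp}, we obtain on this set
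\[L\varphi \leq |h|^2\varphi-\gamma H^{-1}|\nabla h|^2+CH^2, \qquad \big|LH-|h|^2H\big| \leq CH^2,\]
hence
\[Lf \leq 2H^{-1}\langle \nabla H,\nabla f \rangle-\gamma H^{-2}|\nabla h|^2+CH.\]
Let $F=f^pH^{n+2}$ with $p$ large. By Young's inequality,
\begin{align*}
Cp\,f^{p-1}H^{n+1}|\nabla f||\nabla h| &\leq \tfrac{1}{2}p(p-1)f^{p-2}H^{n+2}|\nabla f|^2+Cf^pH^n|\nabla h|^2, \\
Cp\,f^{p-1}H^{n+3} &\leq f^pH^{n+4}+C_p\,H^{n+4-p}.
\end{align*}
It follows that
\[LF \leq -\gamma p^2f^{p-2}H^{n+2}|\nabla f|^2-\gamma p\,f^pH^n|\nabla h|^2+Cf^pH^{n+4}+C_p.\]

Fix a cutoff function $\zeta$ on $\Omega'$ which vanishes near $\partial\Omega'$ and equals $1$ outside $\{v<2T\}$. By Lemma \ref{collar}, $N$ has bounded geometry over $\{T \leq v \leq 2T\}$. Moreover, $|\nabla_{e^T}\zeta| \leq C\eps$ by \eqref{trans}, and the area of $N$ is at most $C/\eps$. Since $\Div_Ne^T=-\eps VH$, we have
\[\int_N\zeta\,LF \geq \int_N\zeta FVH-\frac{C_p}{\eps} \geq -\frac{C_p}{\eps}.\]
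Consequently, the integrals
\[I_0=\int_N\zeta f^pH^{n+4}, \quad I_1=\int_N\zeta f^{p-2}H^{n+2}|\nabla f|^2, \quad I_2=\int_N\zeta f^pH^n|\nabla h|^2\]
satisfy
\begin{equation}\label{energy}
p^2I_1+pI_2 \leq CI_0+C_p/\eps.
\end{equation}

We next use the following form of Simons' identity, as in \cite[Section 3]{BH}:
\[\nabla_{(i}\nabla_{j)}h_{lm}-\nabla_{(l}\nabla_{m)}h_{ij}=Y_{ijlm}+O(H), \qquad Y=h \otimes h^2-h^2 \otimes h.\]
On $\{f>0\}$, we have $|Y|^2=\sum_{i,j}\lambda_i^2\lambda_j^2(\lambda_i-\lambda_j)^2 \geq \gamma H^6$. We contract the identity with $\zeta f^pH^{n-2}Y$ and integrate by parts. The term $O(H)$ contributes at most $C\int\zeta f^pH^{n+2}$, which can be absorbed up to an error $C_p/\eps$. Thus
\[I_0 \leq Cp\sqrt{I_1I_2}+CI_2+\frac{C_p}{\eps} \leq Cp^{-\frac{1}{2}}(p^2I_1+pI_2)+\frac{C_p}{\eps}.\]
For $p$ sufficiently large, this and \eqref{energy} give $I_0 \leq C_p/\eps$.
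\end{proof}

\section{Blow-up limits}

Let $\eps_j \to 0$, and let $x_j \in \Omega'$ be points with $r_j=W(x_j) \to 0$. By Lemma \ref{collar}, these points stay away from $\partial\Omega'$. We dilate $\Omega' \times \R$ by the factor $r_j^{-1}$ about $(x_j,0)$, and put $U_j=r_j^{-2}(U-U(x_j,0))$. In normal coordinates, the ambient metrics converge to the Euclidean metric. The level sets of $U_j$ move with velocity $|DU_j|^{-1}=H+cr_j$.

\begin{lemma}\label{blowup}
Suppose that $|D^2u_{\eps_j}| \leq A$ on $\Omega' \cap \{W<r_j\}$. Then a subsequence of the rescaled flows converges to a model, locally smoothly on $\R^{n+2} \times (-\infty,0]$. The derivatives of $U_j$ at the origin converge to those of the arrival time of the model.
\end{lemma}

\begin{proof}
The functions $\min\{|DU_j|,1\}$ are $A$-Lipschitz. After passing to a subsequence, they converge to a function $\omega$ with $\omega(0)=1$. Since the sets $\{U_j \leq t\}$ are monotone in $t$, we may assume that they converge locally in the Hausdorff sense for every $t$. Let $O_t$ be the complement of the limit.

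\textit{Step 1: The set $\{\omega>0\}$.} On this set, the curvature of the level sets is locally bounded by \eqref{comp}, and interior estimates bound all its derivatives. Since $\Div\nu>0$, the area of a level set in a ball is at most the area of the boundary of that ball. Hence the flows locally consist of a bounded number of ordered sheets, which subconverge smoothly to mean curvature flows with $S_{k+1}(h) \geq \theta H \geq 0$ and $|h| \leq CH$.

These limit sheets are weakly convex. Indeed, before rescaling,
\[\int_\R\int_{N_t \cap \{|z| \leq 1\}}G\,dt=2\eps\int_NG\]
for every function $G \geq 0$ which is independent of $z$. Suppose that $\lambda_1<-\eta H$ at some point of a limit sheet. For $G=H^{n+4}1_{\{\lambda_1 \leq -\eta H\}}1_{\Omega'}$, the left hand side is then at least a positive multiple of $r_j^{n+3}r_j^{-n-4}$. This contradicts Proposition \ref{Lp}.

The sheet through the origin has $H=1$ there at time $0$. The next sheet on its inner side, if there is one, has the opposite orientation and $H \geq 0$. It therefore cannot pass through the origin. So the inner side of the first sheet determines a component $K_0$ of $O_0$. For $t \leq 0$, let $K_t$ be the component of $O_t$ which contains $K_0$.

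\textit{Step 2: $K_t$ is convex.} Suppose that a smooth domain touches $\partial K_t$ from the inside at a point $y$. After making the contact strict, we find small translates of this domain which touch $\{U_j=t\}$ from the inside at points converging to $y$. If the domain contains a ball of radius $\rho$ tangent at $y$, it follows that
\begin{equation}\label{ball}
\omega(y) \geq \min\Big\{\frac{\rho}{n+1},1\Big\}.
\end{equation}
By Step 1, the touching domain has nonnegative principal curvatures at $y$. A connected open set with this property is convex \cite[Section 2.1]{Hormander}.

\textit{Step 3: $\omega>0$ on $\partial K_t$.} Suppose that $y \in \partial K_t$ and $\omega(y)=0$. Near $y$ we have $|D^2U_j| \leq A$. So $U_j$ subconverges in $C^1$ near $y$ to a function $U_\infty$ with $U_\infty(y)=t$ and $DU_\infty(y)=0$. In particular, $\bar{B}_\rho(y) \subset K_{t-A\rho^2}$ for small $\rho$. Let $\mathcal{T}$ be the open tangent cone of $K_t$ at $y$, and let $\hat{U}$ be a $C^1_{\rm loc}$-limit of the functions $\ell^{-2}(U_\infty(y+\ell\,\cdot)-t)$ along a sequence $\ell \to 0$.

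Let $a \in \mathcal{T}$, $\xi \neq 0$, and $0<s<1$. For small $\ell$, the points $y+\ell a/s$ and $y+\ell\xi$ lie in the convex set $K_{t-A\ell^2|\xi|^2}$. Hence so does $y+\ell(a+(1-s)\xi)$. Letting $\ell \to 0$ and then $s \to 0$, we obtain $\hat{U}(a+\xi) \geq -A|\xi|^2$. Since $\hat{U}=0$ on $\partial\mathcal{T}$, it follows that $D\hat{U}=0$ on $\partial\mathcal{T}$. On the other hand, some point of $\partial\mathcal{T}$ is touched from the inside by a unit ball. By \eqref{ball} and scaling, $D\hat{U} \neq 0$ at that point. This is a contradiction.

\textit{Step 4: Conclusion.} Near each of its points, the convex hypersurface $\partial K_t$ agrees with one of the sheets from Step 1. Hence the boundaries $\partial K_t$ form a smooth, convex, ancient mean curvature flow. Suppose that, for some $t$, the boundary $\partial K_t$ is empty or $H$ vanishes somewhere on it. By the strong maximum principle, $K_t$ is the whole space, a halfspace, or a slab. Comparison with large spheres, or with the compact ancient solutions which sweep out a slab \cite{BLT}, then gives $K_0=K_t$. This is impossible, since $H=1$ at the origin. Thus $K_t$ is a model. By Theorem \ref{bll}, every point outside $K_0$ lies on some $\partial K_t$. Near that point, $U_j$ converges smoothly to the arrival time of the model, because $H>0$. Hence there are no further sheets.
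\end{proof}

\begin{proposition}\label{canonical}
For any sequence $x_j \in \Omega'$ with $W(x_j) \to 0$, the conclusion of Lemma \ref{blowup} holds. Moreover, there is an $r_0>0$ such that, for small $\eps$,
\begin{align}
|D^lu_\eps| &\leq C_l\,W^{2-l} && \text{on } \Omega', \quad l \geq 2, \label{deriv} \\
S_k(-D^2u_\eps) &\geq \theta_1 && \text{on } \Omega' \cap \{W \leq r_0\}. \label{kconc}
\end{align}
Finally, for each $\eta>0$ there is an $r(\eta)>0$ such that $D^2u_\eps \leq \eta g$ on $\Omega' \cap \{W \leq r(\eta)\}$.
\end{proposition}

\begin{proof}
We claim that $W$ has a uniform positive lower bound on the compact set $\Omega' \cap \{|D^2u_\eps| \geq A\}$. If not, we choose points $x_j$ which minimize $W$ on this set and satisfy $W(x_j) \to 0$. Then Lemma \ref{blowup} applies, and the limit contradicts Proposition \ref{models}. This proves the claim. The hypothesis of Lemma \ref{blowup} therefore holds for every sequence, once $j$ is large.

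By the claim and Lemma \ref{exist}, $W$ is comparable to $W(x)$ on a ball of radius $W(x)/C$ about any point $x$. So \eqref{deriv} follows from \eqref{comp} and interior estimates for the flow. Since $D^2U=D^2u_\eps \oplus 0$, we have $S_k(-D^2u_\eps) \geq S_{k+1}(-D^2U)$. The remaining assertions now follow from Proposition \ref{models} and Theorem \ref{bll}.
\end{proof}

\section{Proof of Theorem \ref{weak}}

Along a sequence $\eps \to 0$, the functions $u_\eps$ converge uniformly to a function $u$. By Lemma \ref{collar} and \eqref{deriv}, $u$ agrees with $v$ near $\partial\Omega$, is positive in the interior, and belongs to $C^{1,1}(\Omega)$. On $\Omega'$, the convergence is in $C^1$, and it is smooth away from $Z$. Thus the level sets of $u$ move with velocity $|Du|^{-1}=H+c$ away from $Z$. The curvature eigenvalues of $M_t \times \R$ are $0,\lambda_1,\dots,\lambda_n$. Hence Proposition \ref{pinch} gives the lower bound for $\lambda_1+\dots+\lambda_k$, and \eqref{deriv} gives the derivative estimates. The Hessian inequalities in Proposition \ref{canonical} are convex conditions, so they hold for $u$ almost everywhere on $\{|Du|<r_0\}$ and $\{|Du|<r(\eta)\}$, respectively. (We take $r_0$ and $r(\eta)$ so small that these sets lie in $\Omega'$.) The second of them gives the lower bound for $\lambda_1$.

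By Taylor's theorem, $\mu \leq C/|Du| \leq CH$. Consider now points $x_j \notin Z$ with $H(x_j) \to \infty$. We choose $\eps_j$ so small that $\eps_j+\|u_{\eps_j}-u\|_{C^1(\Omega')} \leq H(x_j)^{-3}$. By Proposition \ref{canonical}, the domains $\{u \geq u(x_j)\} \times \R$, dilated by $H(x_j)$, subconverge smoothly to the final time slice of a model. By Proposition \ref{models}, any tangent ball of radius less than $n-k+1$ at the base point lies inside these domains for large $j$. Hence $\limsup\mu(x_j)/H(x_j) \leq \frac{1}{n-k+1}$. This proves the inscribed radius estimate.

It remains to estimate the dimension of $Z$. Let $x_j \in Z$ and $\ell_j \to 0$. A subsequence of the functions $\ell_j^{-2}(u(\exp_{x_j}(\ell_j\,\cdot))-u(x_j))$ converges in $C^1_{\rm loc}$ to a concave function $\hat{u}$ with $S_k(-D^2\hat{u}) \geq \theta_1$. The critical set of $\hat{u}$ is convex, and $\hat{u}$ is constant on it. It has dimension at most $k-1$, because the restriction of $\hat{u}$ to any $k$-plane is strictly superharmonic. Consequently, given $\eta>0$, the set $Z \cap B_\ell(x)$ can be covered by $C(n)\,\eta^{1-k}$ balls of radius $\eta\ell$ centered in $Z$, for all $x \in Z$ and all sufficiently small $\ell$. Iterating this and letting $\eta \to 0$ gives $\dim Z \leq k-1$. \qed

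\section{Proof of Theorem \ref{surgery}}

Let $r>0$ be small. We multiply the metric and the function $u$ by $r^{-2}$, so that $\kappa$ and $c$ are replaced by $r\kappa$ and $rc$. All constants in this section are independent of $r$. We have $|D^2u| \leq C$ and $|D^lu| \leq C_l\,|Du|^{2-l}$. Moreover, $S_k(-D^2u) \geq \theta_1$ almost everywhere on $\{|Du| \leq 10\}$.

\begin{lemma}\label{morse}
There exist $\beta>0$ and a smooth function $\tilde{u}$, equal to $u$ on $\{|Du| \geq \frac{1}{2}\}$, such that
\[\|\tilde{u}-u\|_{C^1} \leq \tfrac{1}{8}, \qquad |D^l\tilde{u}| \leq C_l \ \ (l \geq 2), \qquad |D\tilde{u}|+|\det D^2\tilde{u}| \geq \beta,\]
and $S_k(-D^2\tilde{u}) \geq \frac{1}{2}\theta_1$ on $\{|Du| \leq 10\}$.
\end{lemma}

\begin{proof}
Let $u^\rho$ be the convolution of $u$, defined by means of the exponential map, with a mollifier of small fixed radius $\rho$. As $r \to 0$, the form $D^2u^\rho$ is an average of $D^2u$ up to an error $o(1)$. On $\{\frac{1}{4} \leq |Du| \leq \frac{1}{2}\}$, the function $u^\rho-u$ is $O(\rho)$ in $C^2$. Let $\chi$ be a cutoff function which equals $1$ on $[0,\frac{1}{4}]$ and $0$ on $[\frac{1}{2},\infty)$. Since $S_k$ is concave, the function $u+\chi(|Du|)(u^\rho-u)$ has all the required properties, with room to spare, except for the one involving $\beta$. That property needs to be arranged only on $\{|Du| \leq \frac{1}{4}\}$.

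Consider a $C^3$-bounded family of functions on a closed Euclidean ball, and let $\eta>0$. By Sard's theorem and compactness in $C^2$, there is a $\beta'>0$ such that every $f$ in the family admits a linear function $\ell$ with
\[|D\ell| \leq \eta, \qquad |D(f+\ell)|+|\det D^2f| \geq \beta'.\]
We cover $\{|Du| \leq \frac{1}{4}\}$ by balls of a small fixed radius whose doubles lie in $\{|Du|<\frac{1}{2}\}$. We can do this so that the balls split into a bounded number of families, in each of which the doubled balls are disjoint. We treat these families in turn. At stage $i$, we add a linear function as above, in normal coordinates and with $\eta=\eta_i$, on each ball of the $i$-th family. We cut it off inside the doubled ball. This gives a lower bound $\beta_i$ on these balls. We choose $\eta_1$ small, and each $\eta_i$ small compared to $\eta_1$ and $\beta_1,\dots,\beta_{i-1}$. Then all the earlier lower bounds survive up to a factor $\frac{1}{2}$.
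\end{proof}

By Lemma \ref{morse}, there is a small constant $s>0$ such that the balls $B_{2s}(p)$ about the critical points $p$ of $\tilde{u}$ are disjoint and lie in $\{|Du|<\frac{1}{2}\}$, and such that $|D\tilde{u}| \geq C^{-1}\min\{s,d\}$. Here $d$ is the distance from the critical set. Let $\zeta_p$ be a standard cutoff function which equals $1$ on $B_s(p)$ and is supported in $B_{2s}(p)$. For a small constant $\sigma>0$, we define
\[f_t=\tilde{u}-t-2\sigma\sum_{\tilde{u}(p) \leq t+\sigma}\zeta_p, \qquad A_t=\{f_t \geq 0\}, \qquad \Sigma_t=\{f_t=0\}.\]
If $\sigma$ is small enough, $f_t$ has the same critical points as $\tilde{u}$, and $S_k(-D^2f_t) \geq \frac{1}{4}\theta_1$ on $\{|Du| \leq 10\}$. By construction, $|f_t(p)| \geq \sigma$ at each critical point. Hence $\Sigma_t$ keeps a definite distance from the critical set.

Let $m=\max\{|Du|,1\}$. This function is uniformly Lipschitz, and $|Df_t|$ is comparable to $m$ on $\Sigma_t$. Thus the hypersurfaces $\Sigma_t$ have uniformly bounded geometry and tubular neighborhoods of uniform size. They agree with $M_t$ on $\{m>1\}$, and they satisfy
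\begin{equation}\label{margin}
S_k(h) \geq kr\kappa+\frac{1}{Cm}, \qquad |h| \leq \frac{C}{m}.
\end{equation}
This follows from Theorem \ref{weak} where $m>1$, and from the bound for $S_k(-D^2f_t)$ elsewhere.

Let $0<\tau<\sigma/2$ be a small constant, and put $t_j=j\tau$. We construct the domains $E^j_{t_j}$ inductively, subject to the following condition:
\begin{itemize}
\item[$(*)$] $E^j_{t_j}$ is obtained from $A_{t_j}$ by moving $\Sigma_{t_j}$ to the normal graph of a function $w$. Here $w=0$ on $\{m \leq 4\}$ and $\sum_{l \leq 3}|\nabla^lw| \leq \tau/m$. Moreover, $|u-t_j| \leq \tau^4$ on $\partial E^j_{t_j} \cap \{m \geq 2\}$.
\end{itemize}
For $j=0$, this holds with $E^0_0=\Omega$ and $w=0$.

\textit{The flow.} Assume $(*)$. By short time existence in bounded geometry, the flow $E^j_t$ exists on $[t_j,t_{j+1}]$ if $\tau$ is small. Its boundary is a normal graph over $\Sigma_{t_j}$ with uniform parabolic $C^{2,\alpha}$-bounds, and the $C^2$-norm of the graph function tends to $0$ as $\tau \to 0$. Over $\{m \geq \frac{3}{2}\}$, the solution $M_t$ is also such a graph. The difference $y$ of the two graph functions solves a homogeneous, linear, uniformly parabolic equation with uniformly H\"older continuous coefficients. Initially, $y$ vanishes on $\{\frac{3}{2} \leq m \leq 4\}$. Hence $|y| \leq Ce^{-1/(C\tau)}$ on $\{\frac{7}{4} \leq m \leq \frac{7}{2}\}$. For small $\tau$, this gives
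\begin{equation}\label{lag}
|u-t| \leq \tau^4
\end{equation}
on $\partial E^j_t \cap \{2 \leq m \leq 3\}$. The level sets $M_{t \pm \tau^4}$ are smooth solutions of the flow in $\{m \geq 3\}$. By the comparison principle, \eqref{lag} holds on $\partial E^j_t \cap \{m \geq 3\}$ as well. Note that the constant in \eqref{lag} is the same as in $(*)$, so the errors do not accumulate.

It follows that $|y| \leq C\tau^4/m$ on $\{m \geq 2\}$. On $\{m \geq 3\}$, the local Schauder estimates give $\sum_{l \leq 2}|\nabla^ly| \leq C\tau/m$ for all $t \in [t_j,t_{j+1}]$. The interior estimates at scale $\sqrt{\tau}$ give
\begin{equation}\label{end}
\sum_{l \leq 3}|\nabla^ly| \leq C\tau^{\frac{5}{2}}/m \qquad \text{at time } t_{j+1}.
\end{equation}
In particular, \eqref{margin} holds on $\partial E^j_t$, with a larger constant, if $\tau$ is small. The graph function of $\partial E^j_t$ and its first two derivatives are bounded by $C/m$. So $E^j_t$ is the superlevel set of a function with bounded Hessian, whose gradient along $\partial E^j_t$ is comparable to $m$. Hence $\mu \leq C/m \leq CH$.

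\textit{The surgery.} Over $\{m \geq \frac{7}{2}\}$, we write $\partial E^j_{t_{j+1}}$ as a normal graph over $\Sigma_{t_{j+1}}$. We multiply the graph function by a cutoff function of $m$ which equals $0$ for $m \leq 4$ and $1$ for $m \geq 5$, and extend it by zero. This defines $E^{j+1}_{t_{j+1}}$. The bound \eqref{lag} is preserved, because $u$ is monotone along the normal segments. By \eqref{end}, condition $(*)$ holds for $j+1$ if $\tau$ is small.

The modification takes place in $\{m \leq 6\}$, where $H \geq 1/C_2$ on both boundaries by \eqref{margin}. It can be performed in two steps. First, we use the same cutoff function to isotope $E^j_{t_{j+1}}$ to a domain which agrees with $\{f_{t_j} \geq \tau\}$ in $\{m \leq 3\}$; both boundaries are small graphs over $\Sigma_{t_j}$. Second, we deform $f_{t_j}-\tau$ linearly to $f_{t_{j+1}}$. In this step, the zero level passes through the critical points $p$ with $t_j+\sigma<\tilde{u}(p) \leq t_{j+1}+\sigma$, and through no others. At such a point, $-D^2\tilde{u}$ is nondegenerate and has at most $k-1$ negative eigenvalues. So each passage removes a handle of index at most $k-1$.

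The set $A_t$ is empty for $t>\max u+1$, so the construction terminates. Moreover, $\{u \geq t+C\} \subset E^j_t \subset \{u \geq t-C\}$. Returning to the original scale and choosing $r=(C_2\Lambda)^{-1}$, we obtain (i), (ii), and (iii). \qed

\begin{thebibliography}{99}
\bibitem{Andrews}
B.~Andrews, \textit{Contraction of convex hypersurfaces in Riemannian spaces,} J. Diff. Geom. 39, 407--431 (1994)

\bibitem{ALM}
B.~Andrews, M.~Langford, and J.~McCoy, \textit{Non-collapsing in fully non-linear curvature flows,} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30, 23--32 (2013)

\bibitem{BSW}
R.~Bamler, F.~Schulze, and L.~Wang, \textit{Morse resolution of mean curvature flows with cylindrical singularities,} arXiv:2609.18687

\bibitem{BLL}
T.~Bourni, M.~Langford, and S.~Lynch, \textit{Collapsing and noncollapsing in convex ancient mean curvature flow,} J. Reine Angew. Math. 801, 273--305 (2023)

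\bibitem{BLT}
T.~Bourni, M.~Langford, and G.~Tinaglia, \textit{Collapsing ancient solutions of mean curvature flow,} J. Diff. Geom. 119, 187--219 (2021)

\bibitem{Brendle}
S.~Brendle, \textit{A sharp bound for the inscribed radius under mean curvature flow,} Invent. Math. 202, 217--237 (2015)

\bibitem{BH}
S.~Brendle and G.~Huisken, \textit{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds,} Invent. Math. 210, 559--613 (2017)

\bibitem{BHung}
S.~Brendle and P.-K.~Hung, \textit{A sharp inscribed radius estimate for fully nonlinear flows,} arXiv:1603.05295

\bibitem{Donaldson}
S.K.~Donaldson, \textit{Symplectic submanifolds and almost-complex geometry,} J. Diff. Geom. 44, 666--705 (1996)

\bibitem{ES}
L.C.~Evans and J.~Spruck, \textit{Motion of level sets by mean curvature I,} J. Diff. Geom. 33, 635--681 (1991)

\bibitem{GT}
D.~Gilbarg and N.~Trudinger, \textit{Elliptic partial differential equations of second order,} Springer, Berlin, 2001

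\bibitem{HH}
R.~Haslhofer and O.~Hershkovits, \textit{Singularities of mean convex level set flow in general ambient manifolds,} Adv. Math. 329, 1137--1155 (2018)

\bibitem{HK1}
R.~Haslhofer and B.~Kleiner, \textit{Mean curvature flow of mean convex hypersurfaces,} Comm. Pure Appl. Math. 70, 511--546 (2017); theorem numbers refer to arXiv:1304.0926

\bibitem{HK2}
R.~Haslhofer and B.~Kleiner, \textit{On Brendle's estimate for the inscribed radius under mean curvature flow,} Intern. Math. Res. Not. 15, 6558--6561 (2015)

\bibitem{Hormander}
L.~H\"ormander, \textit{Notions of convexity,} Birkh\"auser, Boston, 1994

\bibitem{Huisken}
G.~Huisken, \textit{Contracting convex hypersurfaces in Riemannian manifolds by their mean curvature,} Invent. Math. 84, 463--480 (1986)

\bibitem{HS1}
G.~Huisken and C.~Sinestrari, \textit{Convexity estimates for mean curvature flow and singularities of mean convex surfaces,} Acta Math. 183, 45--70 (1999)

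\bibitem{HS2}
G.~Huisken and C.~Sinestrari, \textit{Mean curvature flow with surgeries of two-convex hypersurfaces,} Invent. Math. 175, 137--221 (2009)

\bibitem{Langford}
M.~Langford, \textit{The optimal interior ball estimate for a $k$-convex mean curvature flow,} Proc. Amer. Math. Soc. 143, 5395--5398 (2015)

\bibitem{Lynch}
S.~Lynch, \textit{Convexity estimates for hypersurfaces moving by concave curvature functions,} Duke Math. J. 171, 2047--2087 (2022)

\bibitem{Perelman}
G.~Perelman, \textit{The entropy formula for the Ricci flow and its geometric applications,} arXiv:math/0211159

\bibitem{Sha}
J.-P.~Sha, \textit{$p$-convex Riemannian manifolds,} Invent. Math. 83, 437--447 (1986)

\bibitem{Sz}
G.~Sz\'ekelyhidi, \textit{Mean convex flows with surgery,} arXiv:2606.00964

\bibitem{White1}
B.~White, \textit{A local regularity theorem for mean curvature flow,} Ann. of Math. 161, 1487--1519 (2005)

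\bibitem{White2}
B.~White, \textit{Subsequent singularities in mean-convex mean curvature flow,} Calc. Var. PDE 54, 1457--1468 (2015)

\bibitem{Wu}
H.~Wu, \textit{Manifolds of partially positive curvature,} Indiana Univ. Math. J. 36, 525--548 (1987)
\end{thebibliography}
\end{document}
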